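\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\ovl}{\overline}

\begin{document}
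\title[Finiteness of an Isogeny Class]{Finiteness of an Isogeny Class over Totally Real and Totally $p$-adic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yap \cite{Yap26} has reproved Faltings' theorem that isogeny classes of abelian varieties over number fields are finite. We prove that they remain finite over the field of all totally real numbers, over the field of all totally $p$-adic numbers, and over the finitely generated extensions of these fields. In particular Tate's conjecture on homomorphisms holds there. This follows from an isogeny estimate of Masser--W\"ustholz type in which the degree of the ground field is replaced by the inverse of the proportion of its embeddings into $\R$ or $\Q_p$. We also show that finiteness fails if $\R$ or $\Q_p$ is replaced by any proper finite extension.
\end{abstract}

\maketitle

\section{Introduction}
Xie and Yang \cite{XY26} have found a proof of Faltings' isogeny theorem \cite{Fal83} that works at a single place of a number field. Building on it, Yap \cite{Yap26} reproved the finiteness of isogeny classes over number fields. Our purpose is to show that a condition at a single place forces this finiteness even over fields of infinite degree.

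Let $p\le\infty$ be a place of $\Q$, with $\Q_\infty=\R$. Let $\Q^{\mathrm{t}p}$ be the field of algebraic numbers all of whose conjugates lie in $\Q_p$.

\begin{theorem}\label{Main1}
Let $L$ be a subfield of a finitely generated extension of $\Q^{\mathrm{t}p}$, and let $A$ be an abelian variety over $L$. Then the abelian varieties that are $L$-isogenous to $A$ form finitely many $L$-isomorphism classes.
\end{theorem}

Nothing is assumed about the reduction or the endomorphisms of $A$. By the argument of Tate and Zarhin, which is valid over any field (see \cite{ZP09}), it follows that $V_\ell A$ is a semisimple $\Gal(\ovl L/L)$-module and that
\begin{equation}\label{Tate}
\Hom_L(A,B)\otimes\Z_\ell\simeq\Hom_{\Gal(\ovl L/L)}(T_\ell A,T_\ell B)
\end{equation}
for all $A,B$ over $L$ and all primes $\ell$. For finitely generated $L$ these results are due to Faltings. Zarhin \cite{Zar10} extended \eqref{Tate} to the fields $K(\mu_{\ell^\infty})$ with $K$ finitely generated. Theorem \ref{Main1} covers those fields too, since $\Q^{\mathrm{t}\infty}(i)$ contains every CM field. The fields $\Q^{\mathrm{t}p}$ are very far from number fields: every smooth geometrically connected variety over $\Q$ with a $\Q_p$-point has a Zariski dense set of $\Q^{\mathrm{t}p}$-points \cite{MB89}.

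Theorem \ref{Main1} comes from a uniform estimate. Put $\bar p=p$ for finite $p$ and $\bar p=2$ for $p=\infty$. For an abelian variety $A$ over a number field $F$, with stable Faltings height $h(A)$, set
$$\theta_p(F)=\frac{\#\Hom(F,\Q_p)}{[F:\Q]},\qquad \Xi(A)=\frac{\bar p\,\max(1,h(A))}{\theta_p(F)}.$$

\begin{theorem}\label{Main2}
For each $g$ there is a constant $\kappa=\kappa(g)$ with the following property. Let $A$ and $A'$ be $F$-isogenous abelian varieties of dimension $g$ over a number field $F$ with $\theta_p(F)>0$. Then there is an $F$-isogeny $A\to A'$ of degree at most $\Xi(A)^\kappa$, and the $F$-isogeny class of $A$ contains at most $\Xi(A)^\kappa$ isomorphism classes.

For $p=\infty$ and arbitrary $F$, the same holds with $\theta_\infty(F)$ replaced by $\theta_\infty(F_0)/[F:F_0]$, for any subfield $F_0\subseteq F$ with a real place.
\end{theorem}

The bounds of Masser--W\"ustholz \cite{MW93,MW95} and Gaudron--R\'emond \cite{GR23} are polynomial in $h(A)$ and $[F:\Q]$. The choice $F_0=\Q$ recovers a bound of that form. For totally real fields, CM fields and totally $p$-adic fields, the degree disappears altogether. We do not compute $\kappa$, which is far larger than the exponent of \cite{GR23}. Apart from its value, the polynomial dependence on $h(A)$ and $1/\theta_p(F)$ cannot be improved in general (Section \ref{Sharp}).

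One may ask whether other local fields can take the place of $\R$ and $\Q_p$. They cannot. For a place $v$ of a number field $K$, let $K^{\mathrm{t}v}$ be the maximal extension of $K$ in which $v$ splits completely.

\begin{theorem}\label{Main3}
Let $v$ be a place of a number field $K$ above $p\le\infty$.
\begin{enumerate}[\rm(a)]
\item All isogeny classes over $K^{\mathrm{t}v}$ are finite if and only if $K_v=\Q_p$.
\item Let $v$ be finite and let $A/K$ satisfy $\End(A_{\ovl K})=\Z$. The isogeny class of $A$ is finite over every Galois extension of $K$ of finite local degree at $v$ if and only if $A$ does not have potentially good supersingular reduction at $v$.
\end{enumerate}
\end{theorem}

The main step is the following proposition. Fix $(N,\ell)=(3,5)$, unless $p\in\{3,5\}$, in which case fix $(N,\ell)=(4,7)$. Let $X/F$ be principally polarized, with a level $N$ structure over $\ovl F$. Let $\nu\in\End(T_\ell X)$ commute with $\Gal(\ovl F/F)$, be skew-adjoint for the Weil pairing, and satisfy $\nu^2=0$. For $t\in\Q_\ell/\Z_\ell$ the lattice $\Lambda_t=(1+t\nu)T_\ell X$ is Galois stable and self-dual. It defines a principally polarized abelian variety $X_t$ over $F$, which inherits a level structure. Let $s_t$ be its moduli point.

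\begin{proposition}\label{Key}
If the points $s_t$ with $\ell^Mt=0$ are pairwise distinct, then $\ell^M\le\Xi(X)^c$, where $c$ depends only on $\dim X$.
\end{proposition}

Here is the strategy when $F$ is totally real. A basis of $H^1_{\mathrm{dR}}(X)$ gives a basis of each $H^1_{\mathrm{dR}}(X_t)$. So the $s_t$ lift to $\ell^M$ points of height $O(h(X)+M)$ in a frame bundle $\cP$. At every real place, complex conjugation has the same matrix in all these bases, and this is an analytic equation on $\cP$. Suppose that a subvariety $Z$ of small degree contains many of our points. Hecke correspondences let us cut down $Z$ unless its tangent space is constant in the natural trivialization of $T\cP$. If it is constant, then monodromy shows that the analytic equation does not hold identically on $Z$. An interpolation determinant is then small at all real places at once, and the product formula cuts down $Z$ again, with no loss from $[F:\Q]$. In the end two of the $s_t$ coincide. As in Tate's proof over finite fields, such coincidences produce endomorphisms, and here these have small norm.

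Several ideas are borrowed. The determinant method is that of Bombieri--Pila \cite{BP89} and Laurent. The use of polylogarithmic point counts for Galois bounds is due to Schmidt \cite{Sch18} and Binyamini--Schmidt--Yafaev \cite{BSY23}; their counts depend on the degrees of the points. The comparison of a Frobenius centralizer with monodromy is modelled on Lawrence--Venkatesh \cite{LV20}, and our use of weak admissibility on Coleman--Edixhoven \cite{CE98}. The space $\cP$ and its vector fields were studied by Movasati and Fonseca \cite{Fon18}. The passage from endomorphisms to isogenies follows \cite{MW95}.

\medskip
\noindent\textbf{AI Disclosure:} The proofs and the text of this paper were produced by an AI model.

\section{Frames and Frobenius}\label{Frames}
The letter $c$ denotes positive constants that depend only on the dimension $g$ and may change from line to line. Constant factors are absorbed into powers of quantities that are at least $2$. We put $\C_\infty=\C$. The degree of a locally closed subset of affine space is the sum of the degrees of the components of its closure. It is submultiplicative under intersections (B\'ezout) and does not increase under linear projections.

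Let $S/\Z[1/N]$ be the moduli scheme of principally polarized abelian varieties of dimension $g$ with level $N$ structure. We use the following standard facts; see \cite[Chapters IV--VI]{FC90} and \cite{Lan12} for (i) and (ii), and \cite{Mum77} for (iii).
\begin{enumerate}[(i)]
\item There is a smooth projective toroidal compactification $\ovl S$, equivariant for $\mathrm{GSp}_{2g}(\Z/N)$, whose boundary is a relative strict normal crossings divisor. The universal family extends to a semiabelian scheme. Its $H^1_{\mathrm{dR}}$ extends to a symplectic vector bundle $\cH$, with a Lagrangian Hodge subbundle $\Fil$ and an integrable logarithmic connection $\nabla$. The logarithmic Kodaira--Spencer map is an isomorphism.
\item A Hecke correspondence of $\ell$-power degree extends to a proper correspondence on $\ovl S$ over $\Z[1/N\ell]$. On it, the universal isogeny identifies the two pullbacks of $\cH$.
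\item The Hodge metric and a smooth metric on $\cH$ differ by at most a power of the logarithm of the distance to the boundary.
\end{enumerate}

A \emph{frame} at $s$ is a symplectic basis $e$ of $\cH_s$ whose first $g$ vectors span $\Fil_s$. Frames form a torsor $\ovl\cP\to\ovl S$ under the Siegel parabolic $P\subset\mathrm{Sp}_{2g}$. Let $\cP$ be its restriction to $S_\Q$. The ample bundle $\det\Fil$ becomes trivial on $\cP$, so $\cP$ is quasi-affine. We fix an embedding of $\cP$ in an affine space.

Define a $\mathfrak{sp}_{2g}$-valued logarithmic $1$-form $\omega$ on $\ovl\cP$ by $\nabla e=e\,\omega$. By Kodaira--Spencer, $\omega$ trivializes the logarithmic tangent bundle. For $u\in\mathfrak{sp}_{2g}$ let $\partial_u$ be the vector field with $\omega(\partial_u)=u$. Integrability of $\nabla$ gives $[\partial_u,\partial_{u'}]=\partial_{[u,u']}$.

For each place $q$ of $\Q$, fix a norm on $\cH$ over $\ovl S(\C_q)$ and a local height $\lambda_q\ge0$ for the boundary. For $q\nmid N\infty$ we take those given by the integral model. Fix an ample height $h\ge1$ on $\ovl S$. For $y=(s,e)$ put $\mu_q(y)=\lambda_q(s)+\log^+\|e\|_q$, and if $y$ is defined over a number field $F'$ put
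$$\hgt(y)=h(s)+\frac1{[F':\Q]}\sum_q\sum_{\sigma:F'\to\C_q}\mu_q(\sigma y).$$
A morphism of quasi-projective varieties increases heights at most linearly. Hence the Weil height of $y$ in our affine space is at most $c\hgt(y)$.

Let $\cT_m\subseteq\cP\times\cP$ be the set of pairs $(y,y')$ related by a quasi-isogeny $f$ such that $\ell^mf$ is an isogeny and $f$ respects the principal polarizations, level structures and frames.

\begin{proposition}\label{Hecke}
The set $\cT_m$ is a closed subvariety, finite \'etale over both factors, on which the two pullbacks of $\omega$ agree. For $m\ge1$ we have $\deg\cT_m\le c^m$. If $s\in S(F')$ corresponds to $X$, then there is $y\in\cP(F')$ above $s$ such that
$$\hgt(y')\le c\,(\max(1,h(X))+m)\qquad\text{whenever }(y,y')\in\cT_m.$$
\end{proposition}

\begin{proof}
The triples $(y,y',f)$ with given $y$ correspond to the self-dual lattices in $\ell^{-m}T_\ell X$. So they form a finite \'etale cover of either factor. This cover embeds in $\cP\times\cP$ because the two frames determine $f$. The forms agree because $f^*$ is horizontal. By symplectic elementary divisors, $\cT_m$ is the $m$-fold composite of $\cT_1$. It is thus a projection of an intersection of $m$ cylinders over $\cT_1$, which gives the degree bound.

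Let $y'=(s',e')$ lie above $X'$. Then $h(X')\le h(X)+gm\log\ell$. Faltings' comparison with the modular height \cite{Fal83} bounds $h(s')$, and therefore the contribution of the $\lambda_q$, by $c\max(1,h(X'))$. Choose the frame of $y$ from one of finitely many Zariski local sections of $\cP\to S_\Q$, so that $\hgt(y)\le c\,h(s)$. By (ii), each step along $\cT_1$ changes $\log\|e\|_q$ by a bounded amount, and by $0$ if $q\nmid N\ell\infty$. The height bound follows.
\end{proof}

Call an irreducible closed $Z\subseteq\cP$ of dimension $d$, over an algebraically closed field, \emph{homogeneous} if $\partial_u$ is tangent to $Z$ for all $u$ in a $d$-dimensional subspace $\fz\subseteq\mathfrak{sp}_{2g}$. The flows of these vector fields preserve the singular locus of $Z$, which has dimension less than $d$ and so must be empty. Thus $\omega(T_yZ)=\fz$ for all $y\in Z$, and $\fz$ is a Lie algebra. For $b\in P$, the translate $Zb$ is again homogeneous. It has degree at most $c\deg Z$, by B\'ezout on the graph of the action.

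The frame of $y=(s,e)$ identifies $\End\cH_s$ with the matrix algebra $M_{2g}$. Under this identification, $\{u:\operatorname{im}u\subseteq\Fil\subseteq\ker u\}$ is a fixed space $\mathfrak n$ of block matrices. Over $\C$ it is the part of Hodge type $(1,-1)$.

\begin{proposition}\label{Hodge}
Let $Z\subseteq\cP_\C$ be homogeneous and not contained in a fiber of $\cP\to S$, and let $y\in Z$ lie above $X$. Then $\fz$ contains a rational Hodge substructure $\mathfrak m\subseteq\End H^1(X,\Q)$ that is not of type $(0,0)$. In particular $\fz\cap\mathfrak n\ne0$.
\end{proposition}

\begin{proof}
Let $\mathfrak m$ be the Lie algebra of the algebraic monodromy group of the family over $Z$. It is semisimple \cite[4.2.9]{Del71}. It is normalized by the generic Mumford--Tate group \cite{And92}, so it is a Hodge substructure at every point. The connection form on $Z$ has values in $\fz$, so the monodromy lies in the connected analytic group with Lie algebra $\fz$. Thus $\mathfrak m$ lies in the algebraic hull of $\fz$. This hull has the same derived algebra as $\fz$ \cite[7.9]{Bor91}, whence $\mathfrak m=[\mathfrak m,\mathfrak m]\subseteq\fz$.

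If $\mathfrak m$ had type $(0,0)$, then a finite index subgroup of the monodromy group would preserve the Hodge metric as well as a lattice. The monodromy would be finite. By the theorem of the fixed part, $Z$ would map to a point of $S$.
\end{proof}

We now work at $p$. If $p$ is finite, let $k/\Q_p$ have degree at most $c$, and put $\cK=\ovl\cP(O_k)\cap\cP(k)$. If $p=\infty$, let $\cK$ be the set of $(s,e)\in\cP(\C)$ with $\|e\|$ at most a fixed large constant; it is relatively compact in $\ovl\cP(\C)$.

Cover $\ovl\cP$ over $\Z[1/N]$ by finitely many Zariski open sets with \'etale coordinates $z_i$, made of coordinates on $\ovl S$ and on $P$, in which the boundary is $z_1\cdots z_r=0$. Around $y\in\cK$ we use the logarithmic coordinates
$$w_i=z_i/z_i(y)-1\quad(i\le r),\qquad w_i=z_i-z_i(y)\quad(i>r).$$
On a small polydisc $U_y$ in these coordinates, let $\pt$ denote parallel transport from $y=(s,e)$. For $y'=(s',e')\in U_y$ write
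$$e'=\pt(e)\,\Pi_y(y'),\qquad \Log_y(y')=\log\Pi_y(y')\in\mathfrak{sp}_{2g}(\C_p).$$
Then $\omega=\Pi_y^{-1}d\Pi_y$, and $\Pi_y(y'')=\Pi_y(y')\Pi_{y'}(y'')$ for nearby points.

These charts are uniform in $y$. For finite $p$, the matrix of $\omega$ in the basis $dw_i$ is invertible over $O_k[[w]]$. The coefficient of $w^\alpha$ in $\Pi_y$ therefore has denominator dividing $\alpha!$. We take $U_y=\{|w|\le\rho\}$ with $\rho=p^{-2}$. Then $p^{-2}\Log_y(p^2w)$ converges on the closed unit polydisc and is congruent modulo $p$ to an invertible linear map. For $p=\infty$, compactness bounds the matrix of $\omega$ and its inverse on a polydisc of fixed radius, and we take $\rho$ to be a small constant. In both cases $\Log_y^{-1}$ is analytic on $\|u\|\le\rho$. A regular function on $\cP$ has a pole of finite order along the boundary. So for $b\in P(\C_p)$ the affine coordinates satisfy
\begin{equation}\label{Growth}
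\log^+\|\Log_y^{-1}(u)\,b\|\le c\,(1+\mu_p(y)+\log^+\|b\|)\qquad(\|u\|\le\rho).
\end{equation}

\begin{proposition}\label{Classes}
Let $Z\subseteq\cP_{\C_p}$ be homogeneous and let $T\ge2$. The points of $Z\cap\cK$ with $\lambda_p\le T$ can be divided into at most $(\bar pT)^c\deg Z$ classes, so that any $y,y'$ in one class satisfy $y'\in U_y$, $\Log_y(y')\in\fz$ and $\|\Log_y(y')\|\le\rho/\bar p$.
\end{proposition}

\begin{proof}
First divide the points into cells of diameter $\varepsilon$ in logarithmic coordinates. For finite $p$ take $\varepsilon=p^{-3}$. A cell is specified by the reduction modulo $p^3$, the valuations of $z_1,\ldots,z_r$, and their unit parts modulo $p^3$. For $p=\infty$ take $\varepsilon$ to be a constant much smaller than $\rho$, and use boxes in $\log z_1,\ldots,\log z_r$ and the other $z_i$. There are at most $(\bar pT)^c$ cells.

Fix a point $y_0\in Z$ in a cell, and let $d=\dim Z$. Let $I$ be the set of $d$ indices giving the largest Pl\"ucker coordinate of $T_{y_0}Z$ in the coordinates $w$. Let $Y$ be the variety $\{z_i=z_i(y_0):i\in I\}$, which has bounded degree. For any $y\in Z$ in the cell, the set $\Log_y^{-1}(\fz)$ lies in $Z$, being swept out by integral curves of the $\partial_u$ with $u\in\fz$. By the inverse function theorem, or Hensel's lemma, it meets $Y$ transversally at a point $y^*$. Here $\|\Log_y(y^*)\|\le c\varepsilon$, with $c=1$ for finite $p$.

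The point $y^*$ is isolated in $Z\cap Y$, so it has at most $c\deg Z$ possible values. Subdivide the cell accordingly. If $y$ and $y'$ give the same $y^*$, then $\Pi_y(y')=\exp(u)\exp(-u')$ with $u,u'\in\fz$ of norm at most $c\varepsilon$. We conclude by the Campbell--Hausdorff formula.
\end{proof}

The next proposition is the only step that needs the local field to be $\Q_p$ itself.

\begin{proposition}\label{Frobenius}
Let $X$ be principally polarized over $\Q_p$, and let $y=(s,e)\in\cK$ lie above $X$. There is a subalgebra $\mathfrak e\subseteq M_{2g}(\C_p)$ with $\mathfrak e\cap\mathfrak n=0$ and the following property. Suppose that $y'=(s',e')\in\cK\cap U_y$ lies above $X'/\Q_p$, that $(y,y')\in\cT_m$ through a quasi-isogeny $f$ defined over $\Q_p$, and that $\|\Log_y(y')\|\le\rho$. Then $\Log_y(y')\in\mathfrak e$.
\end{proposition}

\begin{proof}
Since $e'=f^*e$, the matrix $\Pi_y(y')$ represents $\pt^{-1}f^*\in\End\cH_s$. An algebra is closed under logarithms, so it suffices to arrange that $\pt^{-1}f^*\in\mathfrak e$.

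We first check that $\pt$ maps $H^1_{\mathrm{dR}}(X/\Q_p)$ to $H^1_{\mathrm{dR}}(X'/\Q_p)$. An element $\tau\in\Gal(\ovl\Q_p/\Q_p)$ changes the level structures of $s$ and $s'$ by the same $\xi\in\mathrm{GSp}_{2g}(\Z/N)$, because $f$ is defined over $\Q_p$. So $\xi^{-1}\tau$ is a semilinear automorphism of $(\ovl S,\cH,\nabla)$ that fixes $s$ and $s'$ and induces $\tau$ on the two de Rham cohomology groups. For finite $p$ it preserves the logarithmic polydisc around $s$. For $p=\infty$ it maps a smaller polydisc containing $s'$ into it, as $\rho$ is small. Hence it commutes with $\pt$.

Let $p=\infty$. Take $\mathfrak e$ to be the commutant of the $\C$-linear involution $F_\infty$ induced by complex conjugation on $X(\C)$. The map $\pt^{-1}f^*$ respects both the Betti and the de Rham real structures, so it lies in $\mathfrak e$. The image of an element of $\mathfrak e\cap\mathfrak n$ is an $F_\infty$-stable subspace of $H^{1,0}$, so it is zero.

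Let $p$ be finite. Over $k$, the variety $X$ is semistable. Its Raynaud uniformization gives a functorial weight filtration $W_0\subseteq W_1\subseteq\cH_s$ with
$$W_0\cap\Fil=0,\qquad W_1+\Fil=\cH_s$$
\cite{CI99}. The filtered space $W_1/W_0$ is $H^1_{\mathrm{dR}}$ of the abelian part of the Raynaud extension. By \cite{BO83} it is $\mathbf D\otimes k$, where $\mathbf D$ is the $F$-isocrystal of the special fiber of that abelian part. Let $\mathcal E$ be the $\Q_p$-algebra of those endomorphisms of $H^1_{\mathrm{dR}}(X/\Q_p)$ which preserve $W_0$ and $W_1$ and act on $W_1/W_0$ through an endomorphism of the $F$-isocrystal $\mathbf D$. Put $\mathfrak e=\mathcal E\otimes_{\Q_p}\C_p$.

The logarithmic polydisc around $s$ is given by a map $\operatorname{Spec}O_k\langle w/p^2\rangle\to\ovl S$ which is constant modulo $p$ and lands in $S$ after inverting $p$. The semiabelian scheme therefore has constant reduction on it, and Raynaud uniformization holds over the whole polydisc (\cite[Chapters II--III]{FC90}, \cite{BL91}). So the $W_i$ form horizontal subbundles, and $W_1/W_0$ carries the Gauss--Manin connection of an abelian scheme with constant reduction. Parallel transport for such a scheme is the identity of $\mathbf D$ \cite{BO83,Ogu84}. By functoriality and the rationality of $\pt$, we get $\pt^{-1}f^*\in\mathcal E$.

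Both $\mathcal E$ and $\Fil$ are defined over $\Q_p$. So it remains to show that $u\in\mathcal E$ vanishes if $\operatorname{im}u\subseteq\Fil\subseteq\ker u$. Let $\mathbf D'$ be the image of $u$ on $\mathbf D$. As a subobject of $\mathbf D$ it has all Hodge weights $1$, so weak admissibility shows that its slopes sum to at least $\dim\mathbf D'$. As a quotient of $\mathbf D$ it has all Hodge weights $0$, so its slopes sum to at most $0$. Hence $\mathbf D'=0$ and $u(W_1)\subseteq W_0\cap\Fil=0$. Since $W_1+\Fil=\cH_s$, we get $u=0$.
\end{proof}

\section{Counting Points in a Hecke Orbit}\label{Counting}
We now prove Proposition \ref{Key}. Write $\theta=\theta_p(F)$ and $F'=F(X[N])$. Choose a frame at $s_0$ by Proposition \ref{Hecke} and transport it to the $X_t$. This gives points $x_t\in\cP(F')$ above $s_t$, for $\ell^Mt=0$, with
$$\hgt(x_t)\le H:=c\,(\max(1,h(X))+M).$$
Since $\nu$ preserves each $\Lambda_t$, we have $(x_t,x_{t'})\in\cT_m$ whenever $\ell^m(t-t')=0$. Throughout this section $Q\ge\bar pH/\theta$.

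\begin{proposition}\label{Determinant}
Let $Z\subseteq\cP_{\ovl\Q}$ be homogeneous, of degree at most $Q$, and not contained in a fiber of $\cP\to S$. Then some polynomial of degree at most $Q^c$ vanishes at all $x_t\in Z$ but not identically on $Z$.
\end{proposition}

\begin{proof}
Let $d=\dim Z$ and choose $d$ coordinates that are algebraically independent on $Z$. Let $\varphi_1,\ldots,\varphi_n$ be the monomials of degree at most $D$ in them, so that $n=\binom{D+d}{d}$. Suppose that no nontrivial combination of the $\varphi_i$ vanishes at all $x_t\in Z$. Then we can choose $y_1,\ldots,y_n$ among these points with
$$\Delta=\det(\varphi_i(y_j))\in F'^{\times}.$$
We must show that $D\le Q^c$.

Put $T=4H/\theta$. The embeddings $\sigma:F'\to\C_p$ with $\sigma(F)\subseteq\Q_p$ have proportion $\theta$. By Markov's inequality, those which also satisfy $\sum_j\mu_p(\sigma y_j)\le nT/2$ have proportion at least $\theta/2$. Fix such a $\sigma$, extend it to $\ovl\Q$, and for finite $p$ let $k=\Q_p\,\sigma(F')$. At least $n/2$ of the points $\sigma y_j$ have $\mu_p\le T$, and we keep only these.

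Next we move them into $\cK$. Choose $b\in P$ with $\log^+\|b\|\le cT$ such that, for one kept point, the frame of $(\sigma y_j)b^{-1}$ is integral over $O_k$ (for finite $p$) or bounded (for $p=\infty$). For finite $p$, all the other frames are then integral, by (ii). For $p=\infty$, all the frames have the same Gram matrix for the Hodge metric. By (iii) each of them is a bounded frame times a matrix of norm at most $T^c$. We divide these matrices into $T^c$ small boxes, keep the most popular box, and adjust $b$. In both cases at least $n/Q^c$ of the points $(\sigma y_j)b^{-1}$ lie in $\cK$.

Apply Proposition \ref{Classes} to $\sigma(Z)b^{-1}$, whose Lie algebra we call $\fz$, and then Proposition \ref{Frobenius}. We find a point $y\in\cK$ and $n'\ge n/Q^c$ indices $j$ such that
$$\sigma y_j=\Log_y^{-1}(u_j)\,b,\qquad u_j\in\fz\cap\mathfrak e,\qquad\|u_j\|\le\rho/\bar p.$$
Proposition \ref{Hodge}, applied through an isomorphism $\C_p\simeq\C$, gives $\fz\cap\mathfrak n\ne0$. Since $\mathfrak e\cap\mathfrak n=0$, we obtain
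\begin{equation}\label{Transverse}
d':=\dim(\fz\cap\mathfrak e)<d.
\end{equation}
If $d'=0$, then $n'=1$ because the $y_j$ are distinct, and $D\le n\le Q^c$. So we may assume that $1\le d'\le d-1$ for every such $\sigma$.

Expand $\sigma\Delta$ along these $n'$ columns. Each minor is $\det(\psi_i(u_j))$, where the $\psi_i$ are analytic on the ball of radius $\rho$ in $\fz\cap\mathfrak e$ and bounded there by $e^{cDT}$, by \eqref{Growth}. Consider the function $\zeta\mapsto\det(\psi_i(\zeta u_j))$ on $|\zeta|\le\bar p$. Expanding the $\psi_i$ in Taylor series, only terms involving $n'$ distinct monomials in $d'$ variables survive. So the function vanishes at $0$ to order at least
$$\sum_{j\le n'}(j^{1/d'}-1)\ge\tfrac12(n')^{1+1/d'}-n'.$$
The Schwarz lemma now gives
$$\log|\sigma\Delta|\le D\sum_j\log^+\|\sigma y_j\|+2n\log n+cnDT-\tfrac14(n')^{d/(d-1)}.$$
At every other embedding of $F'$ into any $\C_q$ we use the trivial bound $D\sum_j\log^+\|\sigma y_j\|$, adding $n\log n$ if $q=\infty$. Since $\log n\le cD$ and $H\le T$, the product formula yields
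$$\frac\theta8\,(n/Q^c)^{d/(d-1)}\le cnDT.$$
Thus $n^{1/(d-1)}\le Q^cD$. As $n\ge D^d/d!$, it follows that $D\le Q^c$.
\end{proof}

Call a coset of $\ell^{-m}\Z_\ell/\Z_\ell$ in $\ell^{-M}\Z_\ell/\Z_\ell$ an \emph{$m$-block}.

\begin{proposition}\label{Induction}
For each $d$ there is $\kappa_d\ge1$, depending only on $d$ and $g$, with the following property. Let $Z\subseteq\cP_{\ovl\Q}$ be closed, of dimension at most $d$ and degree at most $Q$. If $x_t\in Z$ for at least $\ell^m/Q$ elements $t$ of some $m$-block, then $\ell^m\le Q^{\kappa_d}$.
\end{proposition}

\begin{proof}
We use induction on $d$. Replacing $Q$ by $Q^2$, we may assume that $Z$ is irreducible of dimension $d$. If $Z$ lies in a fiber of $\cP\to S$, then it contains at most one $x_t$, since the $s_t$ are distinct, and so $\ell^m\le Q$. This covers $d=0$. If $Z$ is homogeneous and not in a fiber, we apply the induction hypothesis to the hypersurface section given by Proposition \ref{Determinant}. So assume that $Z$ is not homogeneous.

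Choose $d$ coordinates that are algebraically independent on $Z$. Each other coordinate satisfies an irreducible relation $f_i=0$ with them, of degree at most $Q$. The product $J$ of the derivatives of the $f_i$ in their respective extra coordinates is not identically zero on $Z$. Where $J\ne0$, the variety $Z$ is smooth and $T_yZ=\bigcap\ker df_i$.

Let $\fz$ be any subspace of dimension $d$. As $Z$ is not homogeneous, some $\partial_uf_i$ with $u\in\fz$ is not identically zero on $Z$. It is a polynomial of degree at most $Q$ in a fixed finite set of regular functions on $\cP$. Hence, for a constant $a\ge2$, the set
$$Z_\fz=\{y\in Z: J(y)\ne0,\ \omega(T_yZ)=\fz\}$$
lies in a closed set of dimension less than $d$ and degree at most $Q^a$. Let $m'$ be minimal with $\ell^{m'}>Q^{a\kappa_{d-1}}$. We may assume $m\ge m'$. By the induction hypothesis, each $Z_\fz$ contains fewer than $\ell^{m'}/Q^a\le\ell^{m'}/2Q$ points of any $m'$-block.

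Let $Z'\subseteq Z$ be the union of $\{J=0\}$ and the first projections of those components of $\cT_{m'}\cap(Z\times Z)$ that have dimension less than $d$. By Proposition \ref{Hecke}, $\deg Z'\le Q^c$. Suppose that $y,y'\in Z\setminus Z'$ and $(y,y')\in\cT_{m'}$. Near this pair, $\cT_{m'}$ is the graph of a local analytic isomorphism preserving $\omega$. The pair lies on a $d$-dimensional component of $\cT_{m'}\cap(Z\times Z)$, so this isomorphism maps the smooth germ $(Z,y)$ onto $(Z,y')$. Therefore $\omega(T_yZ)=\omega(T_{y'}Z)$.

It follows that the points of an $m'$-block in $Z\setminus Z'$ all lie in a single $Z_\fz$. Summing over $m'$-blocks, fewer than $\ell^m/2Q$ points of our $m$-block lie in $Z\setminus Z'$. So at least $\ell^m/2Q$ of them lie in $Z'$, and the induction hypothesis applies to $Z'$.
\end{proof}

Taking $Z=\cP$ and $m=M$ gives $\ell^M\le((M+1)\,\Xi(X))^c$, and hence $\ell^M\le\Xi(X)^c$. This proves Proposition \ref{Key}.

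\section{Finiteness of Isogeny Classes}\label{Finiteness}
Let $B/F$ be principally polarized of dimension $g$, and let $\cO=\End_F(B)$. Write $\dagger$ for the Rosati involution and $\tr$ for the trace on $V_\ell B$. The norm $|f|=\tr(ff^\dagger)^{1/2}$ is submultiplicative. We want to show that $\cO\otimes\Q$ is spanned by endomorphisms of small norm. We begin with some algebra.

\begin{proposition}\label{Commutant}
Let $R\subseteq\cO\otimes\Q$ be a $\dagger$-stable subalgebra spanned by elements of $\cO$ of norm at most $Q$, where $Q\ge2$. Let $C$ be its commutant in $\End(T_\ell B)$. Then there are $a_i,b_i\in C$ and $r\ge1$ with $\ell^r\le Q^c$ such that
$$\ell^r\psi=\sum_ia_i[b_i,\psi]\qquad\text{for all }\psi\in\End(V_\ell B)\text{ with }\tr(R\psi)=0.$$
\end{proposition}

\begin{proof}
By positivity of $\dagger$, the trace form on $R$ is nondegenerate. So $R$ and $C\otimes\Q$ are semisimple. Let $(a_i)$ and $(b_i)$ be dual bases of $C\otimes\Q$ for the trace form of its regular representation. Then $\sum a_ib_i=\sum b_ia_i=1$, and $\psi'=\sum a_i\psi b_i$ commutes with $C$. Hence $\psi'\in R\otimes\Q_\ell$. For $x\in R$ we have $\tr(x\psi')=\tr(x\psi)=0$, so $\psi'=0$. This says that $\psi=\sum a_i[b_i,\psi]$.

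It remains to bound denominators. The order $R\cap\cO$ has discriminant at most $Q^c$. So its $\ell$-adic completion has index at most $Q^c$ in a maximal order $\tilde R$, and $T_\ell B$ has index at most $Q^c$ in $\tilde\Lambda=\tilde R\,T_\ell B$. The pairs $(\tilde R,\tilde\Lambda)$ fall into finitely many isomorphism classes. Indeed, there are finitely many semisimple $\Q_\ell$-algebras of bounded dimension, their maximal orders are conjugate, and a lattice over a maximal order is determined by its span \cite[\S\S17--18]{Rei75}. We can thus choose the $a_i,b_i$ with bounded denominators on $\tilde\Lambda$, and so with denominators at most $Q^c$ on $T_\ell B$.
\end{proof}

\begin{proposition}\label{Endomorphisms}
The space $\cO\otimes\Q$ is spanned by elements of $\cO$ of norm at most $\Xi(B)^c$.
\end{proposition}

\begin{proof}
Let $R(Q)$ be the $\Q$-algebra generated by the elements of $\cO$ of norm at most $Q$. It is $\dagger$-stable and is spanned by words of length at most $4g^2$, which have norm at most $Q^c$. We claim that if $Q\ge\Xi(B)$ and $R=R(Q)\ne\cO\otimes\Q$, then $R(Q^c)\ne R$. Applying this at most $4g^2$ times proves the proposition.

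Choose $\phi\in\cO\setminus\ell\cO$ with $\tr(R\phi)=0$. Then $\tr(R\phi^\dagger)=0$ too. As in Zarhin's trick, choose $a,b\in\Z_\ell$ with $a^2+b^2=-1$. The vectors $\alpha=(1,0,a,b)$ and $\beta=(0,1,-b,a)$ are isotropic and orthogonal. Give $X=B^4$ the product polarization, and define $\nu\in\End(T_\ell X)$ by
$$\nu_{ij}=\alpha_i\beta_j\,\phi-\beta_i\alpha_j\,\phi^\dagger.$$
Then $\nu$ commutes with Galois, $\nu^\dagger=-\nu$ and $\nu^2=0$. Since $\nu_{12}=\phi$, it is not divisible by $\ell$. So the lattices $\Lambda_t$, for $t\in\Q_\ell/\Z_\ell$, are distinct.

Take $C$ and $r$ from Proposition \ref{Commutant} and let $C$ act diagonally on $\Lambda=T_\ell X$. For $x\in\Lambda$ and $t\in\Q_\ell$,
$$t[b_i,\nu]x=b_i(1+t\nu)x-(1+t\nu)b_ix\in C\Lambda_t.$$
Since $\ell^r\nu=\sum a_i[b_i,\nu]$, we get $t\ell^r\nu\Lambda\subseteq C\Lambda_t$. Put $t_0=\ell^{-M-r}$ and let $t,t'\in t_0+\ell^{-M}\Z_\ell$. Then $t'-t\in t\ell^r\Z_\ell$, so $\Lambda_{t'}\subseteq C\Lambda_t$. By symmetry,
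\begin{equation}\label{Span}
C\Lambda_t=C\Lambda_{t'}.
\end{equation}

We have $\Xi(X_{t_0})\le cQ(M+r)$. So Proposition \ref{Key}, applied to $X_{t_0}$ and $\nu$, gives an $M$ with $\ell^M\le Q^c$ and $t\not\equiv t'\pmod{\Z_\ell}$ as above with $s_t=s_{t'}$. The isomorphism $X_t\to X_{t'}$ that respects polarizations and induces the identity of $X[N]$ is unique, hence defined over $F$. It gives $\gamma\in M_4(\cO[1/\ell])$ with
$$\gamma\gamma^\dagger=1,\qquad\gamma\Lambda_t=\Lambda_{t'},\qquad\gamma\equiv1\pmod N.$$
The entries of $\ell^{2(M+r)}\gamma$ lie in $\cO$ and have norm at most $Q^c$.

Suppose that they all lie in $R$. Then $\gamma$ commutes with $C$, so by \eqref{Span} it preserves the lattice $C\Lambda_t$. Its powers have bounded denominators and bounded norm, so $\gamma$ has finite order. As $N\ge3$, this forces $\gamma=1$, contradicting $\Lambda_t\ne\Lambda_{t'}$. This proves the claim.
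\end{proof}

For $p=\infty$, Proposition \ref{Endomorphisms} remains true with $\theta_\infty(F)$ replaced by $\theta_\infty(F_0)/n$, where $n=[F:F_0]$. To see this, consider the \'etale $F_0$-algebra whose geometric points are the subsets of size one or two of $\Hom_{F_0}(F,\ovl F_0)$. It has degree at most $n^2$ and has a real point above each real place of $F_0$. So one of its factors $F_1$ satisfies $\theta_\infty(F_1)\ge\theta_\infty(F_0)/n^2$, and $F$ embeds in an extension $F_2/F_1$ of degree at most $2$. Apply the proposition to $\Res_{F_2/F_1}B_{F_2}$. Taking a diagonal block gives a small spanning set for $\End_{F_2}(B)\otimes\Q$. Finally, $\Gal(\ovl F/F)$ acts on $\End(B_{\ovl F})$ through a group of isometries of bounded order. Summing over this group gives a small spanning set for $\cO\otimes\Q$.

To pass to isogenies we use a form of the class index argument of \cite{MW95}.

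\begin{proposition}\label{ClassIndex}
Let $B/F$ be an abelian variety and let $\Delta$ be the absolute value of the discriminant of $\cO=\End_F(B)$ for $\tr$. Any two $F$-isogenous abelian subvarieties $A,A'\subseteq B$ are related by an $F$-isogeny $A\to A'$ of degree at most $(2\Delta)^c$.
\end{proposition}

\begin{proof}
Let $\cO'\supseteq\cO$ be a maximal order, of index $n\le\Delta$. The quotient of $B$ by $\bigcap_{f\in n\cO'}\ker f\subseteq B[n]$ has endomorphism ring $\cO'$. Replacing $A$ and $A'$ by their images, we may assume that $\cO$ is maximal.

Torsion-free $\cO$-modules of finite type are now projective \cite[\S21]{Rei75}. So the saturated right ideal $\Hom(B,A)$ is generated by an idempotent $\epsilon$, and $A=\epsilon B$. Thus every abelian subvariety is a direct factor, and we may assume that $A=\epsilon B$ and $A'=\epsilon'B$ are simple. Then $\cO_A=\epsilon\cO\epsilon$ is a maximal order in a division algebra $E$, and its discriminant for the reduced trace divides $\Delta$.

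For each prime $q$, the modules $\epsilon\cO\otimes\Z_q$ and $\epsilon'\cO\otimes\Z_q$ have isomorphic spans and so are isomorphic. Hence $\Hom(A,A')\otimes\Z_q$ is generated over $\cO_A\otimes\Z_q$ by an isomorphism $T_qA\to T_qA'$. It follows that
$$[\Hom(A,A'):f\cO_A]=(\deg f)^{[E:\Q]/(2\dim A)}$$
for every nonzero $f\in\Hom(A,A')$. View $\Hom(A,A')$ as a lattice in $E\otimes\R$, which is one of finitely many real algebras. Minkowski's theorem gives $f\ne0$ whose algebra norm is at most $c$ times the covolume of this lattice. For this $f$ the index is at most $c\sqrt\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
Let $\delta$ be the least degree of an $F$-isogeny $A\to A'$. By Zarhin's trick,
$$B=(A\times A')^4\times(A^\vee\times A'^\vee)^4$$
has a principal polarization over $F$. Dual abelian varieties have the same height \cite{Ray85}, so $h(B)\le16h(A)+4\log\delta$. By Proposition \ref{Endomorphisms} and the paragraph after it, the discriminant of $\End_F(B)$ is at most $\Xi(B)^c$. Proposition \ref{ClassIndex} then gives
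$$\delta\le\big(\Xi(A)(1+\log\delta)\big)^c,$$
and hence $\delta\le\Xi(A)^c$. Since $A$ has at most $Q^{4g^2+1}$ subgroups of order at most $Q$, the bound on the number of classes follows.
\end{proof}

Theorem \ref{Main1} is the case $L_0=\Q^{\mathrm{t}p}$ of the following.

\begin{proposition}\label{Fields}
Let $L_0/\Q$ be algebraic, and suppose that $\theta_p(F)$ is bounded away from $0$ as $F$ runs over the number fields in $L_0$. Then all isogeny classes are finite over any subfield $L$ of a finitely generated extension of $L_0$.
\end{proposition}

\begin{proof}
Any isogeny over $L_0$ is defined over a number field in $L_0$. So Theorem \ref{Main2} settles $L=L_0$. We will use twice that an abelian variety over any field has finitely many abelian subvarieties up to isomorphism \cite{LOZ96}.

Let $L/L_0$ be finite and let $A'$ run over the $L$-isogeny class of $A$. Then $\Res_{L/L_0}A'$ takes finitely many values, and $A'$ is a factor of its base change to $L$. This settles finite extensions.

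In general, we first show that the $A'$ fall into finitely many geometric isomorphism classes. For this we may assume that $L$ is the function field of a normal variety $V/L_0$ over which $A$ extends to an abelian scheme. By descent to a number field and \cite{Noo95}, there is a closed point $x\in V$ at which specialization of geometric endomorphisms is bijective. Every $A'$ extends over $V$, and the fibers $A'_x$ take finitely many values. Specialization is also bijective on geometric homomorphisms between two such $A'$, since the ranks agree and the cokernel is torsion-free. This gives the assertion.

Let $L'/L$ be a finite extension over which all geometric endomorphisms of $A$ are defined. Then all geometric isomorphisms between the $A'$ are defined over $L'$. So $A'_{L'}$ takes finitely many values. We conclude because $A'$ embeds in $\Res_{L'/L}A'_{L'}$.
\end{proof}

\section{Sharpness}\label{Sharp}
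The dichotomy in Theorem \ref{Main3}(a) has a simple source. Drinfeld's upper half plane $\Omega$ has $k$-points $\mathbb P^1(k)\setminus\mathbb P^1(\Q_p)$, and this set is nonempty exactly when $k\ne\Q_p$.

\begin{proof}[Proof of Theorem \ref{Main3}(a)]
If $K_v=\Q_p$, then $\theta_p(F)\ge1/[K:\Q]$ for all $F\subseteq K^{\mathrm{t}v}$, and Proposition \ref{Fields} applies. If $K_v=\C$, then $K^{\mathrm{t}v}=\ovl\Q$ and finiteness fails. So let $p$ be finite and $k=K_v\ne\Q_p$.

Let $\mathcal B/\Q$ be an indefinite quaternion algebra, ramified at $p$ and split at $\ell$. Let $Y_0$ be the quotient of its Shimura curve of maximal level by the Atkin--Lehner involution at $p$. Let $Y_n\to Y_0$ be the $\mathrm{PGL}_2(\Z/\ell^n)$-cover given by level $\ell^n$ structures up to scalars. The \v Cerednik--Drinfeld theorem \cite[III.5]{BC91} gives isomorphisms
$$Y_n^{\mathrm{an}}\simeq\mathcal B'^\times\backslash(\Omega\times\Sigma_n)$$
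over $\Q_p$, compatible as $n$ varies. Here $\mathcal B'$ is a definite quaternion algebra and the $\Sigma_n$ are discrete sets of adelic cosets. The usual unramified twist is absent because we have divided by the involution.

The image of $\Omega(k)\times\Sigma_0$ contains a nonempty open subset $U\subseteq Y_0(k)$. We shrink $U$ to avoid the images of the elliptic points and of the fixed points of the involution. By Moret-Bailly's theorem \cite{MB89}, there is $x\in Y_0(K^{\mathrm{t}v})$ whose image under every $K$-embedding $K^{\mathrm{t}v}\to k$ lies in $U$. The uniformization shows that every point of $Y_n$ above a point of $U$ is $k$-rational. Hence every point of $Y_n$ above $x$ is $K^{\mathrm{t}v}$-rational.

Let $A$ be an abelian surface with quaternionic multiplication corresponding to $x$, over a finite extension $L$ of $K^{\mathrm{t}v}$. By the above, $\Gal(\ovl L/L)$ acts on $T_\ell A$ by scalars. If all isogeny classes over $K^{\mathrm{t}v}$ were finite, the same would hold over $L$, by Weil restriction as before. Then \eqref{Tate} would give $\End(A)$ rank $16$. This is impossible for an abelian surface in characteristic zero.
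\end{proof}

\begin{proof}[Proof of Theorem \ref{Main3}(b)]
Suppose that $A$ is potentially supersingular at $v$. Then an open subgroup of the decomposition group acts on $T_\ell A$ by scalars. So the field $L$ cut out by the projective representation on $T_\ell A$ has finite local degree at $v$. The quotients of $A$ by cyclic subgroups of order $\ell^n$ are defined over $L$. For different $n$ they are not isomorphic, as $\End(A_{\ovl K})=\Z$.

Conversely, suppose that $A$ is not potentially supersingular at $v$, and let $L/K$ be Galois of finite local degree at $v$. For number fields $K\subseteq F\subseteq L$, we run the proof of Theorem \ref{Main2} with the embeddings that induce $v$ on $K$ in place of those into $\Q_p$. They have proportion at least $1/[K:\Q]$ and land in fields $k$ of bounded degree, on which the constants now depend. This bounds isogeny degrees independently of $F$, once we supply a substitute for Proposition \ref{Frobenius} and \eqref{Transverse}. Only varieties $X$ isogenous to powers of $A$ occur.

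Take $\mathfrak e$ to be the algebra of endomorphisms that preserve $W_0$, $W_1$ and the slope decomposition of $W_1/W_0$. The horizontality statements in the proof of Proposition \ref{Frobenius} hold over any $k$ and show that $\pt^{-1}f^*\in\mathfrak e$.

Suppose that $\fz\subseteq\mathfrak e$, and let $V=H^1(A,\Q)$, formed through $\sigma$ and $\C_p\simeq\C$. The matrix entries of the Hodge structure $\mathfrak m$ of Proposition \ref{Hodge} generate a subalgebra $\mathcal U\subseteq\End V$. It is a Hodge substructure, not of type $(0,0)$, and it preserves the weight filtration and slope decomposition of $A$. As $V$ is simple, the radical of $\mathcal U$ kills $V$ and so is zero. The center of $\mathcal U$ is fixed by the connected Mumford--Tate group, so it is $\Q$. Hence $\End V=\mathcal U\otimes\mathcal U'$, where $\mathcal U'$ is the commutant. Since $\End V$ has no part of type $(2,-2)$, the factor $\mathcal U'$ has type $(0,0)$ and equals $\Q$. Thus $\mathcal U=\End V$. So the weight filtration is trivial and there is only one slope, which means that $A$ is potentially supersingular. This contradiction proves \eqref{Transverse}.
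\end{proof}

We finish with the shape of the bound in Theorem \ref{Main2}. A power of $1/\theta_p(F)$ is needed. Indeed, for every prime $n$, a fixed non-CM elliptic curve over $\Q$ acquires a cyclic $n$-isogeny over a field of degree at most $n+1$ with a real place. A power of the height is needed too.

\begin{proposition}\label{Lower}
For every large prime $n$, there are a number field $F$ with $\theta_\infty(F)\ge1/2$ and $F$-isogenous elliptic curves $E,E'$ such that $h(E)\le n^c$ and every isogeny $E\to E'$ has degree at least $n$.
\end{proposition}

\begin{proof}
Put
$$G(x,y)=\sum_{0\le a,b<n}(-1)^{a+bn}\,n^{-(a+bn+1)^2}x^ay^b.$$
Evaluate it on the arc $(x,y)=(j(i\eta),j(in\eta))$, $\eta>1$, of the modular curve $\Phi_n=0$. Let $0\le m<n^2$ and $e^{2\pi\eta}=n^{2(m+1)}$. Then $x^ay^b=e^{2\pi(a+bn)\eta}(1+O(1/n))$. So the term with $a+bn=m'$ is smaller than the term with $a+bn=m$ by a factor asymptotic to $n^{(m'-m)^2}$, and $G$ has sign $(-1)^m$. Hence $G$ has at least $n^2-1$ zeros on the arc.

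The curves $G=0$ and $\Phi_n=0$ have no common component, and they meet in at most $2(n^2-1)$ points. So some Galois orbit of intersection points has at least half of its members on the arc. Take such a member $(x,y)$ and put $F=\Q(x,y)$. Then $\theta_\infty(F)\ge1/2$. The logarithmic height of $\Phi_n$ is $O(n\log n)$ \cite{Coh84}, so taking resultants gives $h(x)\le n^c$. Let $E/F$ have invariant $x$.

An isogeny $\C/\langle1,in\eta\rangle\to\C/\langle1,i\eta\rangle$ is multiplication by some nonzero $\alpha\in\langle1,i\eta\rangle$. Its degree is $|\alpha|^2n\ge n$, with equality only for $\alpha=\pm1$. Dualizing, $E$ has a unique subgroup of order $n$ whose quotient $E'$ has invariant $y$. This subgroup is therefore defined over $F$, and no isogeny $E\to E'$ has smaller degree.
\end{proof}

\begin{thebibliography}{LOZ96}
\bibitem[And92]{And92} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).
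\bibitem[BC91]{BC91} J.-F. Boutot and H. Carayol, \emph{Uniformisation $p$-adique des courbes de Shimura: les th\'eor\`emes de \v Cerednik et de Drinfeld}, Ast\'erisque 196--197 (1991).
\bibitem[BL91]{BL91} S. Bosch and W. L\"utkebohmert, \emph{Degenerating abelian varieties}, Topology 30 (1991).
\bibitem[BO83]{BO83} P. Berthelot and A. Ogus, \emph{$F$-isocrystals and de Rham cohomology I}, Invent. Math. 72 (1983).
\bibitem[Bor91]{Bor91} A. Borel, \emph{Linear algebraic groups}, 2nd ed., Springer, 1991.
\bibitem[BP89]{BP89} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989).
\bibitem[BSY23]{BSY23} G. Binyamini, H. Schmidt and A. Yafaev, \emph{Lower bounds for Galois orbits of special points on Shimura varieties: a point-counting approach}, Math. Ann. 385 (2023).
\bibitem[CE98]{CE98} R. Coleman and B. Edixhoven, \emph{On the semi-simplicity of the $U_p$-operator on modular forms}, Math. Ann. 310 (1998).
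\bibitem[CI99]{CI99} R. Coleman and A. Iovita, \emph{The Frobenius and monodromy operators for curves and abelian varieties}, Duke Math. J. 97 (1999).
\bibitem[Coh84]{Coh84} P. Cohen, \emph{On the coefficients of the transformation polynomials for the elliptic modular function}, Math. Proc. Cambridge Philos. Soc. 95 (1984).
\bibitem[Del71]{Del71} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).
\bibitem[Fal83]{Fal83} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).
\bibitem[FC90]{FC90} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem[Fon18]{Fon18} T. J. Fonseca, \emph{Higher Ramanujan equations and periods of abelian varieties}, arXiv:1807.11044.
\bibitem[GR23]{GR23} \'E. Gaudron and G. R\'emond, \emph{Nouveaux th\'eor\`emes d'isog\'enie}, M\'em. Soc. Math. Fr. 176 (2023).
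\bibitem[Lan12]{Lan12} K.-W. Lan, \emph{Toroidal compactifications of PEL-type Kuga families}, Algebra Number Theory 6 (2012).
\bibitem[LOZ96]{LOZ96} H. W. Lenstra, F. Oort and Yu. G. Zarhin, \emph{Abelian subvarieties}, J. Algebra 180 (1996).
\bibitem[LV20]{LV20} B. Lawrence and A. Venkatesh, \emph{Diophantine problems and $p$-adic period mappings}, Invent. Math. 221 (2020).
\bibitem[MB89]{MB89} L. Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem II}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).
\bibitem[Mum77]{Mum77} D. Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977).
\bibitem[MW93]{MW93} D. Masser and G. W\"ustholz, \emph{Isogeny estimates for abelian varieties, and finiteness theorems}, Ann. of Math. 137 (1993).
\bibitem[MW95]{MW95} D. Masser and G. W\"ustholz, \emph{Factorization estimates for abelian varieties}, Publ. Math. IH\'ES 81 (1995).
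\bibitem[Noo95]{Noo95} R. Noot, \emph{Abelian varieties---Galois representation and properties of ordinary reduction}, Compositio Math. 97 (1995).
\bibitem[Ogu84]{Ogu84} A. Ogus, \emph{$F$-isocrystals and de Rham cohomology II}, Duke Math. J. 51 (1984).
\bibitem[Ray85]{Ray85} M. Raynaud, \emph{Hauteurs et isog\'enies}, Ast\'erisque 127 (1985).
\bibitem[Rei75]{Rei75} I. Reiner, \emph{Maximal orders}, Academic Press, 1975.
\bibitem[Sch18]{Sch18} H. Schmidt, \emph{Counting rational points and lower bounds for Galois orbits}, arXiv:1802.02192.
\bibitem[XY26]{XY26} J. Xie and Z. Yang, \emph{Faltings' isogeny theorem via equidistribution}, arXiv:2609.10302.
\bibitem[Yap26]{Yap26} J. W. Yap, \emph{Finiteness of an isogeny class via equidistribution}, arXiv:2609.13735.
\bibitem[Zar10]{Zar10} Yu. G. Zarhin, \emph{Endomorphisms of abelian varieties, cyclotomic extensions and Lie algebras}, arXiv:1001.3424.
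\bibitem[ZP09]{ZP09} Yu. G. Zarhin and A. N. Parshin, \emph{Finiteness problems in Diophantine geometry}, arXiv:0912.4325.
\end{thebibliography}

\end{document}
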